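\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Small doubling and approximate lattices]{Small doubling and approximate lattices in semi-simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove structure theorems for infinite subsets of semi-simple groups whose hypotheses concern the number of points in large balls, in place of the axioms of an approximate lattice. Let $X$ be a symmetric Zariski-dense subset of a real or $p$-adic simple group of rank one. If $X$ and $X^5$ both grow like $e^{\delta R}$ for some $\delta>0$, however small, then $X^4$ is commensurable with a discrete subgroup or with an arithmetic approximate lattice. When $\delta$ is not maximal, control of $X^3$ suffices and $X$ generates a discrete subgroup.

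The main step is a theorem of Freiman type for infinite sets of isometries of a CAT($-1$) space, which only requires control of $X^2$. We also show that, in semi-simple $S$-adic groups of any rank, a set of positive density whose fifth power has finite density lies in an approximate lattice. For rank one groups and purely exponential growth, these results answer questions of Kazhdan and of Brody--Fisher--Mj--van Limbeek.
\end{abstract}

\maketitle

\section{Introduction}

Call a subset $X$ of a group \emph{symmetric} if $e \in X$ and $X=X^{-1}$. A symmetric subset $\Lambda$ is a \emph{$K$-approximate subgroup} if $\Lambda^2$ is covered by at most $K$ left translates of $\Lambda$. In a locally compact group $G$, a uniformly discrete approximate subgroup $\Lambda$ is an \emph{approximate lattice} if $G=\Lambda\mathcal{F}$ for a set $\mathcal{F}$ of finite Haar measure. Meyer \cite{Meyer} classified the approximate lattices of Euclidean spaces, and Bj\"orklund and Hartnick \cite{BH} asked for a non-commutative version of his theorem. For semi-simple groups the answer is given by matrices with Pisot entries. These are the \emph{arithmetic} approximate lattices $\mathbf{G}(\mathcal{O}_{K,S})$ described in \cite[\S 2]{MachadoSadic}.

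\begin{theorem*}[Hrushovski, {\cite[Thm 7.4]{Hrushovski}}]
An approximate lattice in an adjoint semi-simple $S$-adic group without compact factors is commensurable with a product of lattices and of arithmetic approximate lattices of direct factors.
\end{theorem*}

Machado proved a higher-rank arithmeticity theorem independently \cite{MachadoHigher}, and went on to describe approximate lattices in all $S$-adic linear groups \cite{MachadoSadic, MachadoStructure}.

All these results start from a set that is already an approximate subgroup and already has finite co-volume. The theory of finite sets asks for much less. In Freiman's theorem \cite{Freiman} and in its non-commutative successors \cite{Helfgott, BGTlinear, PS, BGT}, the input is a bound on the size of $X^2$ or $X^3$, and $X$ may be very sparse in the ambient group. The aim of this paper is to prove results of that kind for infinite sets, with size measured by growth.

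Let $G$ act properly by isometries on a metric space with base point $o$. For a semi-simple group this is the symmetric space, the Bruhat--Tits building, or a product of these. Set
$$|g|:=d(o,go), \qquad B_R:=\{g \in G: |g| \leq R\}, \qquad N_X(R):=\#(X \cap B_R).$$

\subsection{Meyer's theorem for thin subsets}
By a \emph{rank one group} we mean a group $G=\mathbf{G}(\mathbb{Q}_v)$, where $v$ is a place of $\mathbb{Q}$ and $\mathbf{G}$ is adjoint, $\mathbb{Q}_v$-simple and of $\mathbb{Q}_v$-rank one. Its \emph{volume entropy} is the number $h$ such that $\vol(B_R) \asymp e^{hR}$.

\begin{theorem}[Meyer's theorem from growth]\label{Theorem: main}
Let $X$ be a symmetric subset of a rank one group $G$ that generates a Zariski-dense subgroup. Suppose that for some $\delta>0$,
$$N_X(R) \gg e^{\delta R} \quad \text{and} \quad N_{X^3}(R) \ll e^{\delta R}.$$
Then $\delta \leq h$ and:
\begin{enumerate}
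\item if $\delta<h$, the group $\langle X \rangle$ is discrete and commensurable with $X^4$;
\item if $\delta=h$ and $N_{X^5}(R) \ll e^{hR}$, then $X^4$ is an approximate lattice, so it is commensurable with a lattice or with an arithmetic approximate lattice.
\end{enumerate}
\end{theorem}

Convex cocompact subgroups, lattices and arithmetic approximate lattices satisfy these growth conditions, and so do their symmetric subsets of positive lower density.

Theorem \ref{Theorem: main} already has content when $X$ is an approximate subgroup, and it bears on two questions about infinite co-volume. Kazhdan asked whether discrete approximate subgroups can have growth rates that discrete subgroups cannot, see \cite[\S 1]{Hrushovski}. Brody, Fisher, Mj and van Limbeek \cite[\S 3.1]{BFMvL} asked whether a discrete Zariski-dense approximate subgroup with almost dense commensurator must be an approximate lattice. This is the approximate version of the Greenberg--Shalom question.

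\begin{corollary}[Thin approximate subgroups]\label{Corollary: approximate subgroups}
Let $\Lambda$ be a uniformly discrete approximate subgroup of a rank one group $G$ that generates a Zariski-dense subgroup. Suppose that $N_{\Lambda}(R) \asymp e^{\delta R}$ with $\delta>0$. Then:
\begin{enumerate}
\item $\Lambda$ is commensurable with a discrete subgroup or with an arithmetic approximate lattice;
\item some discrete subgroup $\Gamma \subset G$ satisfies $N_{\Gamma}(R) \asymp N_{\Lambda}(R)$;
\item if $\Comm_G(\Lambda)$ is not discrete, then $\Lambda$ is an approximate lattice.
\end{enumerate}
\end{corollary}

A consequence for Benoist's problem on irreducible discrete subgroups of products is given in Corollary \ref{Corollary: products}.

We do not settle these questions in full. Our treatment of thin sets needs rank one, and it needs growth to be purely exponential. Some condition of the second kind is unavoidable in Theorem \ref{Theorem: main}. Indeed, the approximate kernel $\Lambda$ of a non-trivial quasimorphism on a Schottky group has $N_{\Lambda^3} \ll N_{\Lambda}$, but it is not commensurable with a subgroup \cite[\S 5]{Hrushovski}.

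\subsection{Freiman's theorem}
Behind Theorem \ref{Theorem: main} is a statement that involves $X^2$ only and makes no use of linearity. Let $Y$ be an unbounded proper CAT($-1$) space whose boundary is doubling for the visual metric. Rank one symmetric spaces and trees of bounded valency are examples.

\begin{theorem}[Small doubling]\label{Theorem: doubling}
Let $X \subset \Isom(Y)$ be symmetric and let $\delta>0$. Suppose that $N_{X^2}(R) \ll e^{\delta R}$, and that every point of $\partial Y$ has a neighbourhood $O$ in $Y \cup \partial Y$ with
$$\#\{x \in X \cap B_R : xo \notin O\} \gg e^{\delta R}.$$
Then there is a subgroup $L \subset \langle X \rangle$ such that:
\begin{enumerate}
\item the closure $H$ of $L$ satisfies $\vol_H(H \cap B_R) \ll e^{\delta R}$;
\item for every $\eta>0$ there is a finite set $F$ such that $N_{X \setminus LF}(R) \leq \eta e^{\delta R}$ for all $R \geq 0$.
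\end{enumerate}
\end{theorem}

The second hypothesis says that $X$ grows at least like $e^{\delta R}$ without concentrating in a single direction. The conclusion says that nearly all of $X$ lies in finitely many cosets of a group that is no larger than $X$. For free groups it takes a purely combinatorial form.

\begin{corollary}[Free groups]\label{Corollary: free groups}
Let $X$ be a symmetric subset of a free group of finite rank, equipped with the word length of a basis. Suppose that $N_X(R) \asymp N_{X^2}(R) \asymp e^{\delta R}$ with $\delta>0$. Then there is a subgroup $L$ with $N_L(R) \asymp e^{\delta R}$ that satisfies part (2) of Theorem \ref{Theorem: doubling}. If also $N_{X^3}(R) \ll e^{\delta R}$, then $X^4$ is commensurable with $\langle X \rangle$.
\end{corollary}

For finite subsets of free and hyperbolic groups, only elementary subgroups obstruct growth \cite{Razborov, DS}. Here every finitely generated subgroup is an obstruction, and the difficulty is to find the subgroup.

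\subsection{Subsets of maximal growth}
At the largest growth rate no assumption on the rank is needed.

\begin{theorem}[Positive density]\label{Theorem: maximal growth}
Let $G=\prod_{v \in S}\mathbf{G}_v(\mathbb{Q}_v)$ be an adjoint semi-simple $S$-adic group without compact factors. Let $X \subset G$ be symmetric and suppose that
$$d:=\liminf_{R \to \infty} \frac{N_X(R)}{\vol(B_R)}>0 \quad \text{and} \quad \limsup_{R \to \infty} \frac{N_{X^5}(R)}{\vol(B_R)} \leq Kd<\infty.$$
Then $X^4$ is a $K^6$-approximate subgroup and an approximate lattice. More precisely, $G=X^4\mathcal{F}$ with $\vol(\mathcal{F}) \leq 1/d$.
\end{theorem}

The closest Euclidean results are those of Lagarias \cite{Lagarias} and Lev--Olevskii \cite{LO}, where $X$ is assumed relatively dense. In Theorem \ref{Theorem: maximal growth} the set $X$ may be confined to a narrow cone.

\subsection{Outline of the paper}
For finite sets, the passage from small doubling to approximate subgroups \cite{Tao} rests on the translation invariance of cardinality. Density in balls is not translation invariant. In \S \ref{Section: conformal measures} we replace it with the boundary measures of Patterson \cite{Patterson} and Sullivan \cite{Sullivan}, built for arbitrary subsets. For approximate subgroups such measures have been studied by Weaver \cite{Weaver}; see \cite{CHT} for the underlying geometric theory.

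In \S \ref{Section: invariant measure} we rescale the measure of $X$ into a $\sigma$-finite measure that is conformal under all of $\langle X \rangle$, although that group may be dense. The rescaling is inspired by the order-two densities of Bedford and Fisher \cite{BF}.

In \S \ref{Section: doubling and tripling} we magnify a subset of the boundary by elements of $X$. Small doubling leaves room for only finitely many limiting pictures, and $L$ is the stabiliser of one of them. The packing arguments used there go back to Ruzsa's covering lemma, see \cite{Tao}.

Theorem \ref{Theorem: maximal growth} is proved in \S \ref{Section: maximal growth}, independently of what precedes. In \S \ref{Section: rank one} we deduce Theorem \ref{Theorem: main} and its corollaries. An appendix contains two facts on doubling spaces.

\subsection{Notation}
We write $X^n$ for the set of products of $n$ elements of $X$, and $\langle X \rangle$ for the group that $X$ generates. Two symmetric sets are \emph{commensurable} if each is covered by finitely many left translates of the other. The group $\Comm_G(X)$ consists of the $g \in G$ such that $gXg^{-1}$ is commensurable with $X$. The notation $f(R) \ll g(R)$ means $f(R) \leq Cg(R)$ for all large $R$, and $\asymp$ means both $\ll$ and $\gg$. Left Haar measures are denoted $\vol$, and $\|\nu\|$ is the total mass of a measure $\nu$. We fix an ultrafilter $\omega$ on $(0,1]$ that converges to $0$, and $\lim_{\omega}$ denotes the limit along $\omega$ in the variable $\eps$.

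\section{Conformal measures of subsets}\label{Section: conformal measures}

Until the end of \S \ref{Section: doubling and tripling}, we fix $Y$ as in Theorem \ref{Theorem: doubling} and a number $\delta>0$.

\subsection{Shadows}
Let $(\cdot|\cdot)$ be the Gromov product based at $o$, extended to $Y \cup \partial Y$. There is $C_0$ such that $(a|c) \geq \min\{(a|b),(b|c)\}-C_0$ for all $a,b,c$. The visual metric on $\partial Y$ is $\varrho(\xi,\zeta):=e^{-(\xi|\zeta)}$, and $B(\xi,r)$ denotes a closed ball for $\varrho$. For $g \in \Isom(Y)$ set
$$|g'|(\xi):=\lim_{y \to \xi} e^{d(o,y)-d(o,gy)}=e^{2(\xi|g^{-1}o)-|g|}.$$
This is a continuous cocycle, and by \cite{Bourdon},
\begin{equation}\label{Eq: conformal}
\varrho(g\xi,g\zeta)^2=|g'|(\xi)\,|g'|(\zeta)\,\varrho(\xi,\zeta)^2.
\end{equation}
The group $\Isom(Y)$ acts on measures on $\partial Y$ by $g \cdot \lambda:=g_*(|g'|^{\delta}\lambda)$. A measure fixed by a subgroup $L$ is called \emph{$L$-conformal}.

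For $r>0$ define
$$U_r(x):=\{\xi \in \partial Y: (\xi|x^{-1}o) \leq r\}$$
and the \emph{shadow}
$$S_r(x):=xU_r(x)=\{\xi \in \partial Y: (\xi|xo) \geq |x|-r\}.$$
The next four properties follow directly from the definitions and the choice of $C_0$.
\begin{enumerate}
\item[(S1)] The complement of $U_r(x)$ has diameter at most $e^{C_0-r}$.
\item[(S2)] On $U_r(x)$ we have $e^{-|x|} \leq |x'| \leq e^{2r-|x|}$.
\item[(S3)] Let $I_r(x):=[|x|-r-C_0-1,\ |x|-r-C_0]$. If $\xi \in S_r(x)$ and $t \in I_r(x)$, then $S_r(x) \subset B(\xi,e^{-t}) \subset S_{r+2C_0+1}(x)$.
\item[(S4)] If $S_r(x)$ meets $S_r(y)$ and $\big||x|-|y|\big| \leq 1$, then $|x^{-1}y| \leq 2r+2C_0+1$.
\end{enumerate}

Call a finite measure $\lambda$ on $\partial Y$ \emph{non-degenerate} if its support has at least two points. By (S1), there are then $r,c>0$ such that $\lambda(U_r(x)) \geq c$ for all $x$. So by (S2),
\begin{equation}\label{Eq: shadow lower bound}
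(x \cdot \lambda)(S_r(x)) \geq ce^{-\delta|x|} \quad \text{for all } x \in \Isom(Y).
\end{equation}

\begin{lemma}[Sullivan]\label{Lemma: Sullivan}
If $L \subset \Isom(Y)$ has a non-degenerate finite conformal measure $\lambda$, then its closure $H$ satisfies $\vol_H(H \cap B_R) \ll e^{\delta R}$.
\end{lemma}

\begin{proof}
By continuity, $\lambda$ is $H$-conformal. Choose $A \subset H$ maximal such that $|a^{-1}b|>1$ for all distinct $a,b \in A$. By (S4) and properness, the shadows $S_r(a)$ with $a \in A$ and $n \leq |a|<n+1$ have multiplicity bounded independently of $n$. So \eqref{Eq: shadow lower bound} gives $N_A(R) \ll e^{\delta R}$. Finally, $H \cap B_R \subset (A \cap B_{R+1})(H \cap B_1)$.
\end{proof}

\subsection{Patterson--Sullivan measures of subsets}
Call $A \subset \Isom(Y)$ \emph{tame} if $N_A(R) \ll e^{\delta R}$. Subsets, inverses and translates of tame sets are tame. For $A$ tame, define a measure on $Y \cup \partial Y$ by
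$$\int f \,d\nu_A:=\lim_{\omega}\ \eps \sum_{a \in A} e^{-(\delta+\eps)|a|}f(ao) \qquad (f \text{ continuous}),$$
and set $m(A):=\|\nu_A\|$. The measure $\nu_A$ is finite and carried by $\partial Y$. It depends on $A$ in a finitely additive way, and it vanishes when $A$ is finite. We have $m(A^{-1})=m(A)$, and $m(A)>0$ if $N_A(R) \gg e^{\delta R}$. The definition of $|g'|$ gives
\begin{equation}\label{Eq: equivariance}
\nu_{gA}=g \cdot \nu_A.
\end{equation}

From now on $X$ is a symmetric set such that $X^2$ is tame and $m(X)>0$. We write $\nu:=\nu_X$ and $\Gamma:=\langle X \rangle$. Note that $\Gamma$ is countable. As $X^{-1}X$ has finitely many points in each ball, (S4) provides constants $C_r$ such that
\begin{equation}\label{Eq: multiplicity}
\sum_{\substack{x \in X \\ t \leq |x| \leq t+1}} \one_{S_r(x)} \leq C_r \quad \text{and} \quad \eps\sum_{x \in X}e^{-\eps|x|}\one_{S_r(x)} \leq 2C_r
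\end{equation}
for all $t \in \mathbb{R}$ and $\eps \in (0,1]$.

\subsection{A density lemma}
The next lemma plays the part of the Lebesgue density theorem.

\begin{lemma}\label{Lemma: density}
Let $\lambda$ be a finite measure on $\partial Y$, let $E \subset \partial Y$ be Borel and let $r,\eta>0$. Then
$$m\big(\{x \in X: \lambda(S_r(x) \setminus E) \leq \eta e^{-\delta|x|}\}\big) \geq \nu(E).$$
\end{lemma}

\begin{proof}
Call this set $X'$ and fix $s>0$. Choose a compact set $E' \subset E$ with $\nu(E') \geq \nu(E)-s$. Choose open subsets $O_1,O_2$ of $Y \cup \partial Y$ with $E' \subset O_1 \subset \overline{O_1} \subset O_2$ and $\lambda(O_2 \setminus E') \leq s$. The set $A:=\{x \in X: xo \in O_1\}$ satisfies $m(A) \geq \nu(O_1) \geq \nu(E)-s$. For all but finitely many $x \in A$ we have $S_r(x) \subset O_2$. So by \eqref{Eq: multiplicity},
$$\eta\, m(A \setminus X') \leq \lim_{\omega}\ \eps\sum_{x \in A}e^{-\eps|x|}\lambda(S_r(x) \setminus E) \leq 2C_r\lambda(O_2 \setminus E') \leq 2C_rs.$$
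Hence $m(X') \geq \nu(E)-s-2C_rs/\eta$. Now let $s$ tend to $0$.
\end{proof}

\section{A conformal measure for the generated group}\label{Section: invariant measure}

For a finite measure $\lambda$ on $\partial Y$ set
$$a_{\lambda}(\xi,t):=\delta t+\log \lambda(B(\xi,e^{-t})).$$
For a function $f$ of the variable $t$, write $M_{\eps}f:=\int_0^{\infty}f(t)\,\eps e^{-\eps t}\,dt$. We first show that $a_{\nu}(\xi,\cdot)$ spends a positive proportion of its time in a bounded interval. We then rescale $\nu$ by the median of these bounded values.

\subsection{Recurrence}

\begin{lemma}\label{Lemma: recurrence}
Suppose that there are finite measures $\lambda,\lambda^*$, with $\lambda$ non-degenerate, such that $x \cdot \lambda \leq \lambda^*$ for all $x \in X$. Then:
\begin{enumerate}
\item $\nu$ has no atoms;
\item if $\nu(E)>0$, there is a compact interval $J$ with
$$\lim_{\omega}\int_E M_{\eps}\big[\one_J(a_{\nu}(\xi,\cdot))\big]\,d\nu(\xi)>0.$$
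\end{enumerate}
\end{lemma}

\begin{proof}
For $x \in X$ we have $x^{-1} \cdot \nu \leq \nu_{X^2}$. So (S2) gives, for every $r'>0$,
\begin{equation}\label{Eq: upper}
\nu(S_{r'}(x))=\int_{U_{r'}(x)}|x'|^{\delta}\,d(x^{-1} \cdot \nu) \leq e^{2\delta r'}m(X^2)e^{-\delta|x|}.
\end{equation}

Take $E$ with $\nu(E)>0$. Using the Lebesgue decomposition of $\lambda^*$ with respect to $\nu$, we may shrink $E$ so that $\lambda^* \leq C\nu$ on $E$ for some $C$. Let $r,c$ be given by \eqref{Eq: shadow lower bound} for $\lambda$, so that $\lambda^*(S_r(x)) \geq ce^{-\delta|x|}$ for $x \in X$. Lemma \ref{Lemma: density}, applied to $\lambda^*$ with $\eta=c/2$, gives $X' \subset X$ with $m(X')>0$ and
\begin{equation}\label{Eq: lower}
\nu(S_r(x) \cap E) \geq \frac{c}{2C}e^{-\delta|x|} \quad \text{for all } x \in X'.
\end{equation}
If $E$ were a single point, it would lie in $S_r(x)$ for infinitely many $x \in X$, and \eqref{Eq: upper} would force $\nu(E)=0$. This proves (1).

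By (S3), \eqref{Eq: upper} and \eqref{Eq: lower}, there is a compact interval $J$ such that $a_{\nu}$ maps $S_r(x) \times I_r(x)$ into $J$ for every $x \in X'$. These sets have multiplicity at most $C_r$. Discard the finitely many $x \in X'$ for which $I_r(x) \not\subset [0,\infty)$. Then
$$M_{\eps}\big[\one_J(a_{\nu}(\xi,\cdot))\big] \geq \frac{\eps}{C_r}\sum_{x \in X'}e^{-\eps|x|}\one_{S_r(x)}(\xi).$$
Integrating over $E$ and using \eqref{Eq: lower}, we find that the limit in (2) is at least $c\,m(X')/(2CC_r)$.
\end{proof}

If $\nu$ is non-degenerate, Lemma \ref{Lemma: recurrence} applies with $\lambda=\nu$ and $\lambda^*=\nu_{X^2}$.

\subsection{Rescaling by the median}

\begin{proposition}[A $\sigma$-finite conformal measure]\label{Proposition: sigma}
Suppose that $\nu$ is non-degenerate. Then there is a $\sigma$-finite $\Gamma$-conformal measure $\sigma$ on $\partial Y$, without atoms, with respect to which $\nu$ is absolutely continuous.
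\end{proposition}

\begin{proof}
Choose weights $p_g>0$ such that $\mu:=\sum_{g \in \Gamma}p_g\,(g \cdot \nu)$ is finite. This measure has no atoms by Lemma \ref{Lemma: recurrence}, and its class is $\Gamma$-invariant. Write $g^{-1} \cdot \mu=e^{c_g}\mu$ for $g \in \Gamma$.

For $\psi \in C_0(\mathbb{R})$, the functions $\xi \mapsto M_{\eps}[\psi(a_{\mu}(\xi,\cdot))]$ have a weak-$*$ limit in $L^{\infty}(\mu)$ along $\omega$. This defines a positive linear map $C_0(\mathbb{R}) \to L^{\infty}(\mu)$ of norm at most $1$. As $C_0(\mathbb{R})$ is separable, the limit has the form $\xi \mapsto \int \psi \,d\tau_{\xi}$ for a measurable family of measures $\tau_{\xi}$ on $\mathbb{R}$ of mass at most $1$. More generally, for any measurable $c:\partial Y \to \mathbb{R}$,
\begin{equation}\label{Eq: shifted limit}
\lim_{\omega}M_{\eps}\big[\psi(a_{\mu}(\xi,\cdot)+c(\xi))\big]=\int \psi(u+c(\xi))\,d\tau_{\xi}(u)
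\end{equation}
in the weak-$*$ sense. This is clear when $c$ takes countably many values, and follows in general from the uniform continuity of $\psi$.

We claim that for $g \in \Gamma$ and almost every $\xi$,
\begin{equation}\label{Eq: tau equivariant}
\tau_{g\xi} \text{ is the image of } \tau_{\xi} \text{ under } u \mapsto u+c_g(\xi).
\end{equation}
Write $\mu':=g^{-1} \cdot \mu$, so that $\mu(gA)=\int_A|g'|^{\delta}d\mu'$ for Borel sets $A$. Fix $\xi$ and set $\ell:=\log|g'|(\xi)$ and $\varphi(t):=-\log \mu'(B(\xi,e^{-t}))$. The function $\varphi$ is non-decreasing and bounded below. By Lemma \ref{Lemma: dimension}, for almost every $\xi$ it is finite and satisfies $\varphi(t) \leq Dt$ for large $t$. Fix $s>0$. By \eqref{Eq: conformal}, for large $t$ we have
$$gB(\xi,e^{-t-s}) \subset B(g\xi,e^{\ell-t}) \subset gB(\xi,e^{-t+s}),$$
and $\log|g'|$ is within $s$ of $\ell$ on $B(\xi,e^{-t+s})$. Therefore, for large $t$,
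$$|a_{\mu}(g\xi,t-\ell)-a_{\mu'}(\xi,t)| \leq \delta s+\varphi(t+s)-\varphi(t-s).$$
A change of variables shows that, as $\eps \to 0$,
$$M_{\eps}\big[\varphi(\cdot+s)-\varphi(\cdot-s)\big]=(e^{\eps s}-e^{-\eps s})M_{\eps}\varphi+o(1) \leq 2sD+o(1).$$
Take now $\psi \in C_0(\mathbb{R})$ Lipschitz. Shifting a bounded function by $\ell$ changes its mean $M_{\eps}$ by $o(1)$, and $s$ is arbitrary. So for almost every $\xi$,
$$M_{\eps}\big[\psi(a_{\mu}(g\xi,\cdot))\big]-M_{\eps}\big[\psi(a_{\mu'}(\xi,\cdot))\big] \longrightarrow 0.$$
By Lemma \ref{Lemma: differentiation}, $a_{\mu'}(\cdot,t)-a_{\mu}(\cdot,t)$ tends to $c_g$ in $\mu$-measure as $t \to \infty$. Hence
$$M_{\eps}\big[\psi(a_{\mu}(g\xi,\cdot))\big]-M_{\eps}\big[\psi(a_{\mu}(\xi,\cdot)+c_g(\xi))\big] \longrightarrow 0 \quad \text{in } L^1(\mu).$$
Composition with $g$ is weak-$*$ continuous on $L^{\infty}(\mu)$. So \eqref{Eq: shifted limit} yields \eqref{Eq: tau equivariant}.

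Let $\Omega:=\{\xi : \tau_{\xi} \neq 0\}$, and for $\xi \in \Omega$ define the median
$$b(\xi):=\inf\big\{u \in \mathbb{R}: \tau_{\xi}((-\infty,u]) \geq \tfrac12\|\tau_{\xi}\|\big\}.$$
By \eqref{Eq: tau equivariant}, $\Omega$ is $\Gamma$-invariant up to a null set and $b \circ g=b+c_g$ almost everywhere on $\Omega$. So $\sigma:=e^{-b}\one_{\Omega}\,\mu$ satisfies
$$g^{-1} \cdot \sigma=e^{-b \circ g}e^{c_g}\one_{\Omega}\,\mu=\sigma.$$

It remains to see that $\nu$ is carried by $\Omega$. Otherwise there is $E \subset \partial Y \setminus \Omega$ with $\nu(E)>0$ on which $|\log(d\nu/d\mu)| \leq C$ for some $C$. Let $J$ be given by Lemma \ref{Lemma: recurrence}, and choose $\psi \geq 0$ in $C_0(\mathbb{R})$ equal to $1$ on the $(C+1)$-neighbourhood of $J$. By Lemma \ref{Lemma: differentiation}, $|a_{\nu}(\cdot,t)-a_{\mu}(\cdot,t)| \leq C+1$ on $E$ outside a set whose measure tends to $0$ as $t \to \infty$. Thus
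$$\int_E\int \psi \,d\tau_{\xi}\,d\mu(\xi) \geq e^{-C}\lim_{\omega}\int_EM_{\eps}\big[\one_J(a_{\nu}(\xi,\cdot))\big]\,d\nu(\xi)>0.$$
This contradicts $E \cap \Omega=\emptyset$.
\end{proof}

\section{Small doubling and small tripling}\label{Section: doubling and tripling}

In this section $\nu$ is non-degenerate and $\sigma$ is given by Proposition \ref{Proposition: sigma}. Inclusions between subsets of $\partial Y$ are understood up to $\sigma$-null sets. Note that $\sigma(gA) \leq e^{\delta|g|}\sigma(A)$ for $g \in \Gamma$.

The measure $\sigma$ may be infinite, so Lemma \ref{Lemma: Sullivan} does not apply to it. Our task is to find a set of finite measure with a large stabiliser. Choose $c_0>0$ so small that $E_0:=\{d\nu/d\sigma \geq c_0\}$ satisfies $\nu(E_0)>m(X)/2$, and set
$$E:=\bigcup_{x \in X}xE_0.$$
For $x \in X$ we have $\nu_{X^2} \geq x \cdot \nu \geq c_0\,\sigma_{|xE_0}$. Hence
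\begin{equation}\label{Eq: E finite}
\nu_{X^2} \geq c_0\,\sigma_{|E},
\end{equation}
and in particular $\sigma(E)<\infty$.

\subsection{Two lemmas}

\begin{lemma}[Magnification]\label{Lemma: magnification}
Let $A,B,W \subset \partial Y$ be Borel sets with $\sigma(A),\sigma(B)<\infty$. For all $\eta>0$,
$$m\big(\{x \in X: \sigma(B \cap x^{-1}(A \setminus W)) \leq \eta\}\big) \geq \nu(W).$$
\end{lemma}

\begin{proof}
The measure $\sigma_{|B}$ is finite and has no atoms. So (S1) gives $r$ such that $\sigma(B \setminus U_r(x)) \leq \eta/2$ for all $x$. By (S2) and conformality,
$$\sigma\big(U_r(x) \cap x^{-1}(A \setminus W)\big) \leq e^{\delta|x|}\sigma_{|A}(S_r(x) \setminus W).$$
Now apply Lemma \ref{Lemma: density} to $\sigma_{|A}$, $W$ and $\eta/2$.
\end{proof}

For a Borel set $E'$ with $0<\sigma(E')<\infty$, define
$$Z_{\eta}(E'):=\{x \in X: \sigma(x^{-1}E_0 \,\triangle\, E') \leq \eta\}.$$
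We say that $E'$ is a \emph{profile} of $X$ if $\inf_{\eta>0}m(Z_{\eta}(E'))>0$.

\begin{lemma}[From a profile to cosets]\label{Lemma: cosets}
Let $E'$ be a profile and let $L:=\{\gamma \in \Gamma: \gamma E'=E'\}$. Let $g \in \Gamma$ be such that $XgX$ is tame. For every $\eta>0$ there is a finite set $F \subset \Gamma$ such that
$$\#\{y \in X \cap B_R: gy \notin LF\} \leq \eta e^{\delta R} \quad \text{for all } R \geq 0.$$
\end{lemma}

\begin{proof}
Write $Z_s:=Z_s(E')$. If $z$ and $z\gamma$ both lie in $Z_s$, then $\sigma(\gamma E' \triangle E') \leq (1+e^{\delta|\gamma|})s$. So if $a,a' \in \Gamma$ and $La \neq La'$, the sets $Z_sa$ and $Z_sa'$ are disjoint for $s$ small enough.

As $s$ decreases to $0$, the measures $\nu_{Z_s^{-1}}$ decrease to a non-zero measure $\nu' \leq \nu$. For a coset $P \in L \backslash \Gamma$ set $X_P:=\{y \in X: gy \in P\}$, and let $\lambda_P$ be the least upper bound of the measures $(gy)^{-1} \cdot \nu'$ for $y \in X_P$. Take distinct cosets $P_1,\ldots,P_k$ and finite subsets $A_i \subset gX_{P_i}$. For $s$ small, the sets $Z_sA_i$ are disjoint subsets of $XgX$. By \eqref{Eq: equivariance}, $\nu_{(Z_sA_i)^{-1}} \geq a^{-1} \cdot \nu'$ for each $a \in A_i$. Since $m$ is additive and invariant under inversion, we obtain
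$$\sum_{P \in L \backslash \Gamma}\|\lambda_P\| \leq m(XgX)<\infty.$$

The measure $g^{-1} \cdot \nu'$ is non-zero and has no atoms. Let $r,c$ be given for it by \eqref{Eq: shadow lower bound}. Then $\lambda_P(S_r(y^{-1})) \geq ce^{-\delta|y|}$ for all $y \in X_P$. By \eqref{Eq: multiplicity},
$$\#\{y \in X_P: n \leq |y| \leq n+1\} \leq c^{-1}C_r\|\lambda_P\|e^{\delta(n+1)}.$$
Summing over $n$ gives $N_{X_P}(R) \leq C\|\lambda_P\|e^{\delta R}$ for all $R \geq 0$, with $C$ independent of $P$. Choose $F$ so that the sum of $\|\lambda_P\|$ over the cosets outside $LF$ is at most $\eta/C$.
\end{proof}

\subsection{Small doubling}

\begin{proposition}\label{Proposition: profile}
The set $X$ has a profile.
\end{proposition}

\begin{proof}
The idea is that, for a suitable $X' \subset X$, the sets $y^{-1}E_0$ and $z^{-1}E_0$ are close as soon as $X'y$ meets $X'z$. There is room in $X^2$ for only boundedly many disjoint translates, so these sets form boundedly many clusters.

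For $W \subset E_0$ and $\eta>0$ define
$$X_{\eta}(W):=\{x \in X: \sigma(E \cap x^{-1}(E \setminus W)) \leq \eta\}, \qquad X_{\eta}:=X_{\eta}(E_0).$$
We have $X_{\eta}(W) \subset X_{\eta}$, and $m(X_{\eta}(W)) \geq \nu(W)$ by Lemma \ref{Lemma: magnification}. As $E_0 \subset E \cap x^{-1}E$ for all $x \in X$,
\begin{equation}\label{Eq: contains E0}
\sigma(E_0 \setminus x^{-1}W) \leq \eta \quad \text{for all } x \in X_{\eta}(W).
\end{equation}

Let $\mathcal{D}$ be the symmetric set of all $g \in \Gamma$ such that $X_s \cap X_sg \neq \emptyset$ for every $s>0$. We claim that $gE_0 \subset E$ for $g \in \mathcal{D}$. Indeed, write $x_1=x_2g$ with $x_1,x_2 \in X_s$. Then $gx_1^{-1}E_0=x_2^{-1}E_0 \subset E$. So \eqref{Eq: contains E0} gives $\sigma(gE_0 \setminus E) \leq e^{\delta|g|}s$, and $s$ is arbitrary.

Take now $y,z \in X_{\eta}$ with $yz^{-1} \in \mathcal{D}$. By the claim, $z^{-1}E_0 \subset E \cap y^{-1}E$. So $z^{-1}E_0 \setminus y^{-1}E_0$ is contained in $E \cap y^{-1}(E \setminus E_0)$, which has measure at most $\eta$. Exchanging $y$ and $z$, we have shown that
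\begin{equation}\label{Eq: close}
y,z \in X_{\eta},\ yz^{-1} \in \mathcal{D} \quad \Longrightarrow \quad \sigma(y^{-1}E_0 \,\triangle\, z^{-1}E_0) \leq 2\eta.
\end{equation}

We next need the translates $X_sy$ to be large. The measures $\nu_{X_s^{-1}}$ decrease to a measure $\nu' \leq \nu$ with $\|\nu'\| \geq \nu(E_0)>\nu(\partial Y \setminus E_0)$. So $\nu'(E_0)>0$. Hence there are $E_1 \subset E_0$ and $c_1>0$ with $\nu(E_1)>0$ and $\nu' \geq c_1\sigma_{|E_1}$. Assume from now on that $\eta \leq \sigma(E_0)/2$. For $y \in X_{\eta}(E_1)$ and any $s>0$, \eqref{Eq: contains E0} gives
$$m(X_sy)=\|y^{-1} \cdot \nu_{X_s^{-1}}\| \geq c_1\sigma(y^{-1}E_1) \geq \tfrac12c_1\sigma(E_0).$$

Equip $X$ with the pseudo-metric $\sigma(y^{-1}E_0 \triangle z^{-1}E_0)$. Suppose that $y_1,\ldots,y_k \in X_{\eta}(E_1)$ are at mutual distances greater than $2\eta$. By \eqref{Eq: close}, $y_iy_j^{-1} \notin \mathcal{D}$ for $i \neq j$. So the sets $X_sy_i$ are disjoint subsets of $X^2$ for $s$ small, and
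$$k \leq k_0:=\frac{2m(X^2)}{c_1\sigma(E_0)}.$$
Thus $X_{\eta}(E_1)$ is covered by at most $k_0$ sets of diameter at most $4\eta$. The point is that $k_0$ does not depend on $\eta$.

For $A \subset X$ set $m'(A):=\inf_{\eta}m(A \cap X_{\eta}(E_1))$. Then $m'$ is finitely additive, $m' \leq m$ and $m'(X) \geq \nu(E_1)$. By the previous paragraph, for each $j \geq 1$ there is $A_j \subset X$ of diameter at most $1/j$ with $m'(A_j) \geq \nu(E_1)/k_0$. No infinite subfamily of the $A_j$ is pairwise disjoint. So by Ramsey's theorem an infinite subfamily is pairwise intersecting. Along it, the functions $\one_{y^{-1}E_0}$ with $y \in A_j$ converge in $L^1(\sigma)$, uniformly in $y$, to some $\one_{E'}$. Each $Z_{\eta}(E')$ contains some $A_j$, so $m(Z_{\eta}(E')) \geq \nu(E_1)/k_0$. Finally, $E' \subset E$, and $E_0 \subset E'$ by \eqref{Eq: contains E0}, because each $A_j$ meets every $X_{\eta}$. So $E'$ is a profile.
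\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: doubling}]
The hypotheses imply that $X^2$ is tame and that $\nu$ is non-degenerate, and nothing else will be used. Let $E'$ be a profile and let $L$ be its stabiliser in $\Gamma$. The measure $\sigma_{|E'}$ is finite, non-degenerate and $L$-conformal. So (1) follows from Lemma \ref{Lemma: Sullivan}. Part (2) is Lemma \ref{Lemma: cosets} with $g=e$.
\end{proof}

\begin{remark}
Small doubling does not control $\langle X \rangle$. Let $L \subset \mathrm{PSL}_2(\mathbb{R})$ be a Schottky group and let $g$ be a hyperbolic element whose fixed points avoid the limit set of $L$. The set $X=L \cup \langle g \rangle$ satisfies the hypotheses of Theorem \ref{Theorem: doubling}. It meets infinitely many cosets of $L$, and it generates a dense subgroup when $g$ is close enough to $e$.
\end{remark}

\subsection{Small tripling}
One more factor removes the exceptional elements.

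\begin{proposition}[Small tripling]\label{Proposition: tripling}
Suppose moreover that $X^3$ is tame. Then $\sigma_{|E}$ is a finite non-degenerate $\Gamma$-conformal measure. If $\Gamma$ is discrete, it is commensurable with $X^4$ and $N_{\Gamma}(R) \ll e^{\delta R}$.
\end{proposition}

\begin{proof}
Let $E_2:=\bigcup_{x \in X}xE$. As in \eqref{Eq: E finite}, $\nu_{X^3} \geq c_0\sigma_{|E_2}$, so $\sigma(E_2)<\infty$. For all $y \in X$,
\begin{equation}\label{Eq: sandwich}
y^{-1}E_0 \subset E \subset y^{-1}E_2.
\end{equation}
So Lemma \ref{Lemma: magnification}, with $A=E_2$, $B=E$ and $W=E_0$, shows that $E$ is a profile. Let $L$ be its stabiliser in $\Gamma$, and fix $g \in X$. We will show that $g \in L$.

Apply Lemma \ref{Lemma: cosets} to $e$ and to $g$. We find a finite set $F \subset \Gamma$ such that
$$m\big(\{y \in X: y \notin LF \text{ or } gy \notin LF\}\big)<\nu(E_0).$$
Choose $\eta>0$ with $\sigma(\gamma^{-1}E \triangle E)>\eta$ for all $\gamma \in F \setminus L$. Set $B:=E \cup \bigcup_{\gamma \in F}\gamma^{-1}E$. By Lemma \ref{Lemma: magnification} there is $y \in X$ such that $y \in LF$, $gy \in LF$ and
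$$\sigma\big(B \cap y^{-1}(E_2 \setminus E_0)\big) \leq \eta.$$
Let $x \in \{e,g\}$ and choose $\gamma \in F$ with $xy \in L\gamma$. Then $\gamma^{-1}E=y^{-1}x^{-1}E$. Since $E_0 \subset x^{-1}E \subset E_2$, we get
$$y^{-1}E_0 \subset \gamma^{-1}E \subset y^{-1}E_2.$$
Comparing with \eqref{Eq: sandwich}, we see that $\gamma^{-1}E \triangle E$ is contained in $B \cap y^{-1}(E_2 \setminus E_0)$. So $\gamma \in L$ by the choice of $\eta$. Thus $y$ and $gy$ both lie in $L$, and so does $g$. This proves $L=\Gamma$, which is the first assertion.

If $\Gamma$ is discrete, it is tame by Lemma \ref{Lemma: Sullivan}. By \eqref{Eq: E finite}, every $\gamma \in \Gamma$ satisfies $m(\gamma X^2)=\|\gamma \cdot \nu_{X^2}\| \geq c_0\sigma(E)$. A maximal family of disjoint translates $\gamma X^2$ with $\gamma \in \Gamma$ is therefore finite. So $\Gamma$ is covered by finitely many left translates of $X^4$.
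\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary: free groups}]
Let $Y$ be the Cayley tree, on which the free group acts discretely. In view of the proof of Theorem \ref{Theorem: doubling} and of Proposition \ref{Proposition: tripling}, it suffices to check that $\nu$ is non-degenerate. The lower bound on $N_L$ then follows from part (2) of that theorem.

Suppose that $\nu$ is carried by a point $\xi$. The stabiliser $P$ of $\xi$ is cyclic, so each coset $gP$ contains a uniformly bounded number of elements of each length. In every non-empty set $X \cap gP$ choose a shortest element, and let $T$ be the set of these elements. The measures $x \cdot \nu$ for $x \in T$ are carried by distinct points and are bounded by $\nu_{X^2}$. Their masses are at least $m(X)e^{-\delta|x|}$. Hence $\sum_{x \in T}e^{-\delta|x|}<\infty$, and therefore $\sum_{x \in X}e^{-\delta|x|}<\infty$. This contradicts $N_X(R) \gg e^{\delta R}$.
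\end{proof}

\section{Subsets of maximal growth in $S$-adic groups}\label{Section: maximal growth}

Let $G$, $X$, $d$ and $K$ be as in Theorem \ref{Theorem: maximal growth}. A translate of $X$ can have arbitrarily small density. We will see that this cannot happen for $X^2$, after which packing arguments apply.

\subsection{Density in balls}
Let $G_o$ be a good maximal compact subgroup of $G$. Moving the base point changes $d$ and $K$ by bounded factors only; we take for $o$ the point fixed by $G_o$, and the constants in Theorem \ref{Theorem: maximal growth} refer to this choice. Then $|g|=\|\kappa(g)\|$, where $\kappa:G \to \mathfrak{a}^+$ is the Cartan projection. Let $\mathcal{P}$ be the full flag variety, $\lambda$ its $G_o$-invariant probability measure and $\beta:G \times \mathcal{P} \to \mathfrak{a}$ the Iwasawa cocycle. For $x \in G$ let $x^+ \in \mathcal{P}$ be the attracting flag given by a Cartan decomposition of $x$. Let $2\rho$ be the logarithm of the modular character of a minimal parabolic subgroup, seen as a linear form on $\mathfrak{a}$. We use the following standard facts, see \cite{BQ, Quint}.
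\begin{enumerate}
\item[(F1)] If $Q \subset \mathfrak{a}$ is a large enough ball about $0$, then $\vol\{g: \kappa(g) \in a+Q\} \asymp e^{2\rho(a)}$ for $a \in \mathfrak{a}^+$.
\item[(F2)] $\int f(\xi)e^{-2\rho(\beta(g,\xi))}d\lambda(\xi)=\int f(g^{-1}\xi)\,d\lambda(\xi)$ for $f \in L^1(\lambda)$ and $g \in G$.
\item[(F3)] Suppose that $x_n^+ \to \xi$ and that the distance from $\kappa(x_n)$ to the walls tends to infinity. Then for every $g \in G$ we have $\kappa(gx_n)-\kappa(x_n) \to \beta(g,\xi)$, and $(x_ng)_*\lambda$ tends to the Dirac mass at $\xi$.
\end{enumerate}

Write $2\rho=h\langle u,\cdot \rangle$ with $h>0$ and $u$ a unit vector. Then $u$ lies in the interior of $\mathfrak{a}^+$. By (F1), $Z(\eps):=\int_Ge^{-(h+\eps)|g|}dg$ is finite and tends to infinity as $\eps \to 0$. In this section we set
$$p_{\eps}(g):=\frac{e^{-(h+\eps)|g|}}{Z(\eps)}, \qquad m_{\eps}(A):=\sum_{a \in A}p_{\eps}(a), \qquad m(A):=\lim_{\omega}m_{\eps}(A).$$
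Summation by parts gives $m(X) \geq d$ and $m(X^5) \leq Kd$.

\begin{lemma}[Translates of $X^2$ are large]\label{Lemma: translates}
For all $g \in G$ we have $m(gX^2) \geq m(X)$.
\end{lemma}

\begin{proof}
As $X^2$ is locally finite, there is a compact neighbourhood of the identity $V$ such that the sets $xV$, $x \in X$, are disjoint. So by (F1), for any open cone around $u$, the sum of $e^{-h|x|}$ over the $x \in X$ with $\kappa(x)$ outside the cone converges. The weights $p_{\eps}$ on $X$ thus concentrate, as $\eps \to 0$, on elements with $|x|$ large and $\kappa(x)/|x|$ close to $u$. For such elements (F3) applies, and $h(|gx|-|x|)$ is close to $2\rho(\beta(g,x^+))$.

Define a measure $\nu$ on $\mathcal{P}$ by $\int f\,d\nu:=\lim_{\omega}\sum_{x \in X}p_{\eps}(x)f(x^+)$. For all $g \in G$ and all continuous $f$ we obtain
\begin{align}
m(gX)&=\int e^{-2\rho(\beta(g,\xi))}\,d\nu(\xi), \label{Eq: Poisson}\\
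\int f\,d\nu&=\lim_{\omega}\sum_{x \in X}p_{\eps}(x)\int f(xg^{-1}\xi)\,d\lambda(\xi). \label{Eq: Fatou}
\end{align}
The measure $g^{-1}_*\lambda$ is bounded by a constant multiple of $v_*\lambda$, uniformly for $v \in V$. The sets $xV$ are disjoint and $p_{\eps}$ is left $G_o$-invariant. So for $f \geq 0$,
$$\sum_{x \in X}p_{\eps}(x)\int f(xg^{-1}\xi)\,d\lambda(\xi) \leq C\int_Gp_{\eps}(y)\int f(y\xi)\,d\lambda(\xi)\,dy=C\int f\,d\lambda,$$
where $C$ depends on $g$ but not on $\eps$ or $f$. It follows that $\nu=\theta\lambda$ for a bounded function $\theta$, and that \eqref{Eq: Fatou} holds for all $f \in L^1(\lambda)$.

By \eqref{Eq: Poisson} and (F2), $m(gx^{-1}X)=\int\theta(xg^{-1}\xi)\,d\lambda(\xi)$. For $x \in X$ this is at most $m(gX^2)$. Taking $f=\theta$ in \eqref{Eq: Fatou} gives
$$m(X)\,m(gX^2) \geq \int\theta^2d\lambda \geq \Big(\int\theta\,d\lambda\Big)^2=m(X)^2. \qedhere$$
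\end{proof}

\subsection{Covering and co-volume}

\begin{proof}[Proof of Theorem \ref{Theorem: maximal growth}]
We claim that for $n \geq 3$ and any $g_1,\ldots,g_k \in X^n$, not necessarily distinct, some element of $G$ lies in $g_iX^2$ for at least $k/K^{n-2}$ indices $i$.

For $n=3$ the sets $g_iX^2$ lie in $X^5$, and each has measure at least $d$ by Lemma \ref{Lemma: translates}. Since $m(X^5) \leq Kd$, the claim follows from the additivity of $m$. For $n>3$, write $g_i=h_ix_i$ with $h_i \in X^{n-1}$ and $x_i \in X$. By induction some $y$ lies in $h_iX^2$ for at least $k/K^{n-3}$ indices. For these indices $y^{-1}g_i \in X^3$, and we apply the case $n=3$ to the elements $y^{-1}g_i$.

In particular, a family of disjoint sets $gX^2$ with $g \in X^8$ has at most $K^6$ members. Taking a maximal family, we find that $X^8$ is covered by at most $K^6$ left translates of $X^4$. So $X^4$ is a $K^6$-approximate subgroup. It is locally finite, hence so is $X^8$, and $X^4$ is uniformly discrete.

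The co-volume is bounded by a packing argument, as in \cite[App. A]{Hrushovski}. Cover $G$ by Borel sets $V_1,V_2,\ldots$ with $V_j^{-1}V_j \cap X^4=\{e\}$. Define inductively $W_j:=V_j \setminus (W_1 \cup \dots \cup W_{j-1})X^4$, and let $W:=\bigcup_jW_j$. Then $WX^4=G$, and the translates $Wz$ for $z \in X^2$ are disjoint. As $G$ is unimodular,
$$\int_Wm_{\eps}(gX^2)\,dg=\int_{WX^2}p_{\eps}(g)\,dg \leq 1.$$
The functions $g \mapsto \log m_{\eps}(gX^2)$ are equicontinuous. So $m_{\eps}(gX^2)$ converges along $\omega$ to $m(gX^2)$ uniformly on compact sets. By Lemma \ref{Lemma: translates}, every compact subset of $W$ has volume at most $1/d$. Take $\mathcal{F}:=W^{-1}$.
\end{proof}

\section{Rank one groups}\label{Section: rank one}

Let $G$ be a rank one group. It is a closed subgroup of $\Isom(Y)$, where $Y$ is its Bruhat--Tits tree or its symmetric space, scaled so as to be CAT($-1$).

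\begin{lemma}\label{Lemma: discrete}
Let $\Gamma \subset G$ be an unbounded Zariski-dense subgroup with a non-degenerate finite conformal measure of exponent $\delta<h$. Then $\Gamma$ is discrete.
\end{lemma}

\begin{proof}
Let $H$ be the closure of $\Gamma$. By Zariski-density, its Lie algebra is an ideal of the Lie algebra of $G$. So $H$ is discrete or open. An unbounded open subgroup of $G$ has finite index: this is clear over $\mathbb{R}$, and over $\mathbb{Q}_p$ it follows from a theorem of Tits \cite{Prasad}. In that case $\vol_H(H \cap B_R) \asymp e^{hR}$, which contradicts Lemma \ref{Lemma: Sullivan}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: main}]
Since $X^2$ is locally finite, $N_X(R) \ll \vol(B_R)$. So $\delta \leq h$. Part (2) follows from Theorem \ref{Theorem: maximal growth} and Hrushovski's theorem.

Suppose that $\delta<h$, and return to the notation of \S \ref{Section: conformal measures}. By Zariski-density, no point of $\partial Y$ is fixed by all of $X$. Since $\nu \neq 0$ and $\nu_{X^2} \geq x \cdot \nu$ for all $x \in X$, the measure $\nu_{X^2}$ is non-degenerate. Lemma \ref{Lemma: recurrence}, with $\lambda=\nu_{X^2}$ and $\lambda^*=\nu_{X^3}$, shows that $\nu$ has no atoms. So $\nu$ is non-degenerate. Part (1) now follows from Proposition \ref{Proposition: tripling} and Lemma \ref{Lemma: discrete}.
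\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary: approximate subgroups}]
Each power of $\Lambda$ is covered by finitely many translates of $\Lambda$, so Theorem \ref{Theorem: main} applies. This gives (1). If $\delta=h$, then $\Lambda$ is an approximate lattice, and any uniform lattice of $G$ satisfies (2).

If $\delta<h$, then $\Gamma:=\langle \Lambda \rangle$ satisfies (2), and we have to show that $\Comm_G(\Gamma)$ is discrete. The Poincar\'e series of $\Gamma$ diverges at its critical exponent $\delta$. So $\Gamma$ has a unique conformal probability measure $\lambda$ of exponent $\delta$, see \cite[Ch. 1]{Roblin}. Given $g \in \Comm_G(\Gamma)$, set $X:=\Gamma \cup \{g,g^{-1}\}$. The set $X^3$ lies in finitely many cosets of $\Gamma$. As in the previous proof, Proposition \ref{Proposition: tripling} gives a non-degenerate finite conformal measure for $\langle X \rangle$. It is a multiple of $\lambda$ by uniqueness. Hence $\lambda$ is $\Comm_G(\Gamma)$-conformal, and Lemma \ref{Lemma: discrete} applies.
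\end{proof}

Benoist asked whether a free group can be discrete in $\mathrm{PSL}_2(\mathbb{R}) \times \mathrm{PSL}_2(\mathbb{R})$ and dense in both factors, see \cite[\S 3.1]{BFMvL}. We conclude with a restriction on any such example.

\begin{corollary}[Irreducible subgroups of products]\label{Corollary: products}
Let $G$ be a finite index subgroup of a rank one group, let $H$ be a locally compact group, and let $\Delta \subset G \times H$ be a discrete subgroup with dense projections to both factors. Let $W \subset H$ be a compact symmetric neighbourhood of the identity. If $\#\big(\Delta \cap (B_R \times W)\big) \asymp e^{\delta R}$ for some $\delta>0$, then $\Delta$ is a lattice.
\end{corollary}

\begin{proof}
Let $p_G$ and $p_H$ be the two projections. The set $\Lambda:=p_G(\Delta \cap (G \times W))$ is a uniformly discrete approximate subgroup commensurated by $p_G(\Delta)$, and $N_{\Lambda}(R) \asymp e^{\delta R}$. Enlarging $W$ does not change its commensurability class, so we may assume that $\langle \Lambda \rangle$ is Zariski-dense. By part (3) of Corollary \ref{Corollary: approximate subgroups}, $G=\Lambda\mathcal{F}$ with $\mathcal{F}$ of finite measure.

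Given $(g,k) \in G \times H$, choose $\gamma_1 \in \Delta$ with $p_H(\gamma_1)^{-1}k \in W$. Then choose $\gamma_2 \in \Delta \cap (G \times W)$ with $p_G(\gamma_1\gamma_2)^{-1}g \in \mathcal{F}$. This shows that $G \times H=\Delta(\mathcal{F} \times W^2)$, so $\Delta$ is a lattice.
\end{proof}

\appendix
\section{Measures on doubling spaces}

Both facts below are known, see \cite{Aldaz} for the first. We include the short proofs because the Besicovitch covering theorem is not available on every boundary. Let $\mu$ be a finite measure on a compact metric space in which every ball of radius $r$ is covered by $N$ Borel sets of diameter at most $r/2$.

\begin{lemma}\label{Lemma: differentiation}
For $f \in L^1(\mu)$, the averages
$$A_rf(\xi):=\frac{1}{\mu(B(\xi,r))}\int_{B(\xi,r)}f\,d\mu$$
converge to $f$ in $L^1(\mu)$ as $r \to 0$.
\end{lemma}

\begin{proof}
If $P$ has diameter at most $r$, then $P \subset B(\xi,r)$ for all $\xi \in P$, so $\int_P\mu(B(\xi,r))^{-1}d\mu(\xi) \leq 1$. The same integral over a ball of radius $r$ is therefore at most $N$. By Fubini's theorem, $A_r$ has norm at most $N$ on $L^1(\mu)$. The statement holds for continuous functions, hence for all $f$.
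\end{proof}

\begin{lemma}\label{Lemma: dimension}
There is $D>0$ such that, for $\mu$-almost every $\xi$, we have $\mu(B(\xi,e^{-t})) \geq e^{-Dt}$ for all large $t$.
\end{lemma}

\begin{proof}
There is $D_0$ such that, for each integer $n \geq 1$, the space is covered by at most $e^{D_0n}$ sets of diameter at most $e^{-n}$. The set of all $\xi$ with $\mu(B(\xi,e^{-n})) \leq e^{-(D_0+1)n}$ thus has measure at most $e^{-n}$. The Borel--Cantelli lemma and monotonicity in $t$ give the result with $D=D_0+2$.
\end{proof}

\end{document}
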